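# A Polynomial-Time $(11/6+\varepsilon)$-Approximation Algorithm for Restricted Assignment

Claude

*Autonomous unpublished manuscript*

**Abstract.** In restricted assignment $(R|p_{ij}\in\{p_j,\infty\}|C_{\max})$, each job has a weight and a set of machines that may process it. Huang and Ott obtained a $(5/3+\beta/3)$-approximation, for $4/7\le\beta<1$, when every job heavier than $\beta$ times the largest weight has at most two machines. We remove this hypothesis and lower the ratio. For every fixed $\varepsilon>0$, we give a deterministic polynomial-time $(11/6+\varepsilon)$-approximation for all instances. To our knowledge, this is the first polynomial-time algorithm for restricted assignment that improves the ratio 2 of Lenstra, Shmoys, and Tardos by a constant.

## 1 Introduction

An instance of *restricted assignment* has a set $\mathcal J$ of $n$ jobs and a set $\mathcal M$ of $m$ machines. Job $j$ has a weight $w_j>0$ and must be assigned to one machine from a given subset. The load of a machine is the total weight of its jobs. We want to minimize the largest load, the *makespan*, whose optimal value is OPT.

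Lenstra, Shmoys, and Tardos [13] gave a 2-approximation and proved that ratios below $3/2$ are NP-hard to achieve. The best polynomial-time ratio has remained $2-1/m$ [15]; see [5] for a recent account. Svensson [16] showed that the configuration LP has integrality gap below 2. Jansen and Rohwedder [11] bounded the gap by $11/6$ and obtained an $(11/6+\varepsilon)$-approximation in quasi-polynomial time. Whether some constant below 2 can be reached in polynomial time was left open.

### Our Result

For every fixed $\varepsilon>0$, we obtain the ratio $11/6+\varepsilon$ in polynomial time (Theorem 1).

Huang and Ott [10] studied *graph balancing with light hyper edges*, where jobs heavier than $\beta$ times the largest weight have at most two machines. Their ratio $5/3+\beta/3$, for $\beta\in[4/7,1)$, is at least $13/7>11/6$. So we improve it throughout its range, and we need no assumption on the heavy jobs. They also report that the method of Ebenlendr, Krčál, and Sgall [8] gives $3/2+\beta/2$ in their setting. We improve that bound for every $\beta>2/3$.

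The result has three limitations. For $\beta\le2/3$, the bound $3/2+\beta/2$ remains better in that special case. We do not close the gap to the lower bound $3/2$. Finally, unlike the algorithm of [10], ours solves a linear program, and the exponent of its running time is a very large function of $\varepsilon$.

### Our Technique

We build on the local search of Svensson [16] and of Jansen and Rohwedder [11], which descends from Haxell's method [9]. Our accounting is adapted from [11]. This includes truncating job values, setting aside stuck small jobs, locking a machine only against big jobs below a threshold, and pairing a machine that waits for a huge job with one that refuses a small job. Making progress in batches is the lazy-update idea of [2] and [1]. Treating alternating paths as matroid exchanges follows [7] and [3].

Our main procedure is recursive. It receives jobs that should move and a number $k$, the *surplus*, which certifies that some of them can. It moves jobs of total value proportional to $k$. Every recursive call has a surplus that is larger by a constant factor, and only $\mathrm{poly}(y)$ calls have surplus below $yk$. This gives polynomial time.

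The difficulty, noted in [11], is that a chain of big jobs with different weights may overload many machines along its way. We use two further ideas.

1. Many such machines provide a large surplus themselves. Long chains can therefore be shortened, discarded and rebuilt many times, because the calls involved have large surplus.
2. The LP solution identifies the machines on which evicting a job gains almost no surplus. On exactly these machines it is cheap to forbid lighter big jobs, so we can remove most such jobs in advance.

### Related Work

For two job weights, polynomial-time ratios below 2 were obtained in [6] and [1], and the ratio $7/4+\varepsilon$ in [3]. When every job has at most two machines, the ratio $7/4$ is known [8], and the configuration LP has gap at most $1.749$ [12]. Schwartz and Yeheskel [14] extended the setting of [10] to light jobs with unrelated weights, with ratio $\max\{11/6,\,5/3+\beta/3\}$.

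## 2 Preliminary

Fix $\varepsilon\le1/100$ such that $1/\varepsilon$ is a multiple of 6. We use two known results.

- **Configuration LP** [4] (see also [11]). In polynomial time one can compute a number $t\le(1+\varepsilon)\mathrm{OPT}$ and, for each machine $i$, a random set $C_i$ of jobs, given by a distribution of polynomial support. The jobs in $C_i$ can be assigned to $i$ and weigh at most $t$ in total. The numbers $x_{ij}=\Pr[j\in C_i]$ satisfy $\sum_i x_{ij}=1$ for all $j$.
- **Rounding** [13]. A fractional assignment with loads at most $t$ can be rounded in polynomial time to an assignment with loads at most $t$ plus the largest job weight.

Scale the weights so that $t=1$. A job is *small* if $w_j\le1/2$ and *big* otherwise. Each $C_i$ contains at most one big job. Let $s$ be the largest small weight, or 0 if there is none. Let $H\in[2/3,5/6]$ be the least multiple of $\varepsilon$ with $H\ge(2+s)/3$, and put
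$$R=1+H+5\varepsilon<2,\qquad R'=R-2\varepsilon .$$

A big job is *huge* if $w_j\ge H$ and *medium* otherwise. Round the medium weights down to multiples of $\varepsilon$. The *value* of a job is $z_j=\min\{w_j,H\}$. The value of a big job is also called its *class*. We write $z(i)$ for the total value on machine $i$.

Let $\lambda$ be the largest power of 2 that is at most $\varepsilon^3$, and let $\eta=\varepsilon^2\lambda$ and $D=\varepsilon^{-3}$. Then choose a sufficiently large power of two $\Delta_0$, and last a sufficiently small $\mu>0$. Constants hidden in $O$ and $\Omega$ depend on $\varepsilon$ but never on $\mu$.

Let $q_{ic}$ be the probability that $C_i$ contains a job of class $c$. Class $c$ is *dominant* on $i$ if $q_{ic}\ge1-\eta$. A machine has at most one dominant class.

**Schedules and seats.** A *schedule* assigns all small jobs and some big jobs, so that each machine has load at most $R$ and at most one job of each class.

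A big job of class $c$ on machine $i$ occupies the *seat* $(i,c)$. This seat *admits* every job of class $c$ that can be assigned to $i$ and can replace the occupant without raising the load above $R$. An unassigned job occupies a *dummy seat*, which admits only that job. The value of a seat is that of its occupant.

Every perfect matching of the big jobs to seats that admit them gives a schedule. Indeed, on each machine only the weight in the huge seat can change.

**Definition 1.** Suppose that $j$ can be assigned to $i$. If $i$ has no huge seat, then $j$ *fits* on $i$ if the load plus $w_j$ is at most $R$ and, for big $j$, there is no seat $(i,z_j)$. If $i$ has a huge seat, then $j$ fits if it is small and the non-huge load plus $w_j$ is at most $R-1$.

**Definition 2.** A *system* marks some seats and small jobs as *active items* and orders the active seats linearly. All dummy seats are active. Each machine is in one of four states.

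| State | Active items on the machine | Locked for | Credit |
|---|---|---|---|
| free | none | nothing | $0$ |
| single | one seat, of class $c$ | classes $\le c$ | $\varepsilon(1-q_{ic})$ |
| double | two or more seats | all classes | $2\varepsilon$ |
| closed | any | all classes and all small jobs | value of its active items, minus 1 |

A machine with a dominant class may also be *guarded*, which locks it for all classes below the dominant one. The *surplus* and the *reduced surplus* are
$$\Sigma=(\text{value of dummy seats})+(\text{sum of credits})-\eta\cdot\#\text{guarded},\qquad \Sigma^-=\Sigma-\varepsilon\cdot\#\text{closed}.$$

**Definition 3.** The following operations are *legal* for a system.

- **Push.** Move a small job to a non-closed machine on which it fits.
- **Exchange.** Let a big job $j$ fit on a machine $i$ that is not locked for $z_j$. Create the seat $(i,z_j)$. Delete an old seat such that a perfect matching of big jobs to seats still exists, and reseat the big jobs accordingly. If some active seat can be deleted, delete the first such seat in the order.

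Thus locks on classes restrict only the creation of seats, not the reseating. An active item that is pushed or deleted stops being active, and its value counts as *progress*. A single or double machine that loses an active seat becomes closed, with no new active items.

A system $\mathcal K$ *extends* $\mathcal L$ if it has all active items and locks of $\mathcal L$, and the ordered active seats of $\mathcal L$ form an initial segment of its own. An operation that is legal for $\mathcal K$ is legal for $\mathcal L$, and it preserves this relation. We form extensions by guarding machines, making free machines single, making free or single machines double (activating all their seats), and *closing* non-closed machines (activating all their items).

**Proposition 1.** *The following holds.*

1. *Always $\Sigma\le n$.*
2. *Progress $p$ deletes at most $2p$ active seats, closes at most $2p$ machines, and lowers $\Sigma$ and $\Sigma^-$ by at most $3p$.*
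3. *Closing machine $i$ raises $\Sigma^-$ by at least $z(i)-1-3\varepsilon$. This is at least $1-H+2\varepsilon$ if some small job can be assigned to $i$ but does not fit.*

*Proof.* A credit never exceeds the value of the active items on the machine. Seats have value at least $1/2$, and non-closed machines have credit in $[0,2\varepsilon]$. These facts give everything but the last statement. If a small job does not fit on $i$, then $z(i)>H+(R-1)-s\ge2-H+5\varepsilon$. ∎

A *slot* is any object with a specified set of big jobs that it admits. For a family $X$ of slots, let $\rho(X)$ be the largest number of them that can be matched to distinct jobs. This is the rank function of a transversal matroid. The current set $B$ of seats is a basis.

**Lemma 1.** *Fix an initial segment $S$ of the active seats and a family $X$ of additional slots. Legal operations never decrease $\rho((B\setminus S)\cup X)$.*

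*Proof.* By Definition 1, no operation shrinks the set of jobs admitted by a surviving seat. So we may regard these sets as fixed and consider an Exchange that replaces $b$ by $b'$. If $b\in S$, then $B\setminus S$ only gains $b'$. Otherwise, by the choice of $b$, the fundamental circuit of $b'$ avoids $S$. Then the span of $B\setminus S$ does not change. ∎

The rest of the paper proves the following lemma.

**Lemma 2.** *There is a polynomial-time procedure* Improve *that takes a schedule and a system $\mathcal L$ with surplus $k\ge1/2$ and $\Sigma^-\ge0$, and makes progress at least $\mu k$ by legal operations. It pushes no inactive job off a machine that is closed at the start.*

**Conventions for one call.** Let $U_0$ be the set of machines closed at the start, so $|U_0|\le k/\varepsilon$. The call ends as soon as its progress reaches $\mu k$. We therefore always assume that the progress on $\mathcal L$ is still below $\mu k$.

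The *gain* of an extension is its reduced surplus minus the initial reduced surplus of $\mathcal L$. For an extension $\mathcal K$ with gain at least $g$, the subroutine $\mathrm{Run}(\mathcal K,g)$ calls Improve on $\mathcal K$ repeatedly until it has made progress $g/10$. By Proposition 1, each of these calls has $\Sigma^-\ge0$ and surplus at least $k+g/2$. So at most $1/\mu$ calls are needed.

A sequence of Runs is *cheap* if all of them have $g=\Omega(k)$ and, for every $y\ge1$, only $O(y^{O(1)})$ of them have $g\le yk$. Our sequences will be cheap. In particular, the surplus grows by a constant factor in each recursive call. Since it never exceeds $n$, we may assume by induction that the recursive calls are correct.

**Proposition 2.** *Consider a loop whose Runs have $g=\Omega(k)$. Suppose that a potential $\Psi\ge0$ is $O(g)$ before each Run and falls by $\Omega(k)$ from one Run to the next. Then the loop terminates and is cheap.*

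*Proof.* After the first Run with $g\le yk$, only $O(y)$ more can follow. ∎

## 3 The Small-Job Case

We begin with the case in which the LP moves many active small jobs out of $U_0$:
$$\sum_{j\text{ active and small}}\ \sum_{i\notin U_0}w_jx_{ij}\ \ge\ k/10.\tag{1}$$

> **Algorithm 1.** Push active small jobs as long as possible. Let $T$ be the set of non-closed machines to which some active small job can be assigned. Extend $\mathcal L$ by closing $T$, and apply Run with $g=|T|/8$. Drop the extension and repeat.

The LP puts weight at most 1 on each machine. Hence (1) and Proposition 1 give $|T|\ge k/10-3\mu k\ge k/20$. The gain is at least $|T|/6-3\mu k\ge g$, as Run requires.

Let $\Psi=\sum_{i\in T}z(i)\le2|T|$. The set $T$ only shrinks. A Run removes value at least $g/10-\mu k$ from $T$, and the pushes add less than $\mu k$. By Proposition 2, the loop is cheap and terminates. It can terminate only by reaching progress $\mu k$.

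## 4 The General Case

From now on, assume that (1) fails. We then look for chains in which a big job leaves an active seat and displaces a second big job, which displaces a third, and so on. The last job needs a new seat, and we must make room for it.

Room is made by evicting other items, and the recursion can do so only if activating them gains surplus. Activating a seat gains at least $\varepsilon\eta$ unless its class is dominant. So when a seat of the dominant class is in the way, the chain continues through it. Small jobs need a different argument. A machine that waits for a huge job may lose about $1-H$ when closed. It has to share this loss with a machine of its own that refuses one of its small jobs. The small jobs of different chains must therefore go to mostly different machines.

### 4.1 Formal description of the algorithm

The *key class* $\kappa_i$ of a single machine is the class of its active seat. The key class of a free machine is its dominant class, if it has one. The seat $(i,\kappa_i)$, if present, is the *pivot* of $i$.

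**Definition 4.** A *request* consists of a big job $j$, a machine $i$, and a *plan*. Here $j$ can be assigned to $i$, and $i$ is not locked for $z_j$. The plan gives some small jobs on $i$ a *target*, which is another machine, outside $U_0$, to which the job can be assigned. Let $r$ be the weight of the small jobs on $i$ without a target when the request is made.

The request is *blocked* if $j$ is huge, $\kappa_i$ exists, and $r+\kappa_i+w_j>R'$. It is *passing* if $i$ has a pivot and, in addition, the request is blocked or $z_j\le\kappa_i$. Otherwise it is *final*. We require:

- **(R1)** If $j$ is medium, there is no seat $(i,z_j)$. If $j$ is huge, then $r+w_j\le R'$.
- **(R2)** If the request is blocked, $i$ has no seat of a class below $\kappa_i$.
- **(R3)** If the request is passing, $i$ is free.

We also allow *trivial* requests, in which $i$ has no pivot, $j$ fits on $i$, and the plan is empty. These are exempt from (R1) and (R2).

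A passing request is *up*, *level* or *down* according as $z_j<\kappa_i$, $z_j=\kappa_i$ or $z_j>\kappa_i$. By (R1), the job of a level request is huge.

Removing items from $i$ keeps a request valid, though it may turn a passing request into a final one. The one exception is that a single machine may become closed. Its requests are then *void*, and we still count them as final.

For a set $E$ of requests, define a bipartite graph $G(E)$. One side consists of the big jobs. The other side consists of the inactive seats and some *empty slots*. Its edges are as follows.

- An *ordinary edge* joins an inactive seat to each job it admits.
- A passing request is an edge from its job to the pivot. If the pivot is later deleted, it stays in the graph as an empty slot.
- A request that is final when made is an edge from its job to a spare empty slot. Each machine has one spare slot.

The current seating matches all inactive seats. A *chain* is an augmenting path for this matching. It starts at the occupant of an active seat and ends with a final request.

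Let $a_E\in\mathbb R^{\mathcal M}$ be the *target vector* of $E$. Its entry $a_E(u)$ is the sum, over all requests, of the weight of the jobs with target $u$ that are still on the request's machine. We write $\|\cdot\|$ for the Euclidean norm.

**Lemma 3.** *With a cheap sequence of Runs, we can find a set $E$ of $O(k)$ requests such that $\|a_E\|^2=O(k)$ and $G(E)$ has $\Omega(k)$ vertex-disjoint chains ending on distinct machines.*

**Lemma 4.** *Given such a set, we can reach progress $\Omega(k)$ on $\mathcal L$ with legal operations and a cheap sequence of Runs.*

> **Algorithm 2** (Improve). If (1) holds, apply Algorithm 1. Otherwise apply Lemma 3 and then Lemma 4.

Lemma 3 is proved in Sections 4.2 and 4.3, and Lemma 4 in Section 4.4. In both, the work outside the recursive calls is polynomial.

*Proof of Lemma 2.* Choose $\mu$ below the constant of Lemma 4. Then Algorithm 2 makes progress $\mu k$. It directly pushes only active jobs and jobs on machines outside $U_0$, and its extensions activate nothing on $U_0$. By induction, no inactive job is pushed off $U_0$.

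For the running time, group the Runs by the dyadic range of $g/k$. By cheapness there are constants $c,C>0$ such that the surpluses $k'$ of the recursive calls satisfy
$$\sum (k/k')^{\alpha}\ \le\ \frac1\mu\sum_{h\ge0}C\,2^{Ch}\,(1+c2^h)^{-\alpha}.$$
For a large constant $\alpha$, the right side is at most $1/2$. By induction, the recursion tree has at most $1+\sum 2(n/k')^\alpha\le2(n/k)^\alpha$ nodes. ∎

**Theorem 1.** *For every fixed $\varepsilon>0$, restricted assignment has a deterministic polynomial-time $(11/6+\varepsilon)$-approximation algorithm. Moreover, the makespan is at most $(5/3+\varepsilon)\mathrm{OPT}+w^*/3$, where $w^*$ is the largest job weight not exceeding $(1/2+\varepsilon)\mathrm{OPT}$, or 0 if there is none.*

*Proof.* Assign the small jobs by rounding $x$, which gives loads at most $3/2$. While some big job is unassigned, call Improve on the system in which all machines are free and unguarded. Each call deletes a dummy seat, and none is ever created. So at most $n$ calls are needed.

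A machine has at most three big jobs, so restoring the medium weights adds at most $3\varepsilon$. The makespan is thus at most $(5/3+s/3+9\varepsilon)t$, where $s\le1/2$ and $st\le w^*$. Rescaling $\varepsilon$ finishes the proof. ∎

### 4.2 Proof of Lemma 3

Let $n_0$ be the initial number of inactive seats, and define
$$v(E)=\min\{\lceil k\rceil,\ (\text{matching number of }G(E))-n_0\}.$$
Below the cap $\lceil k\rceil$, this is the maximum number of disjoint chains plus the number of deleted active seats. The latter is at most $2\mu k$.

Along a chain, the class changes only at up and down requests. So at most $1/(3\varepsilon)$ up requests occur without a down request between them. Consequently,
$$\nu\text{ chains with }d\text{ down requests in total contain at most }(\nu+d)/\varepsilon\text{ non-level requests.}\tag{2}$$

A machine is *bad* if it is free in $\mathcal L$, has a dominant class, and has a seat of a lower class. Let
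$$\omega_i=\sum_j w_j\sum_{u\in U_0}x_{uj},$$
where $j$ ranges over the small jobs on $i$ at the start of the call. Then $\omega_i\le2$ and $\sum_i\omega_i\le k/\varepsilon$. Sort the machines by non-increasing $\omega_i$. Let $P_\delta$ consist of the first $\lfloor\delta k/\lambda\rfloor$ machines, or of all machines if there are fewer. We call $P_\delta$ *tidy* if it contains at most $\delta k$ bad machines.

The next lemma finds one augmentation. It is proved in Section 4.3.

**Lemma 5.** *Suppose that $v(E)\le3k/\Delta_0$, that $E$ has at most $2Dk/\Delta_0$ down requests, and that $P_\delta$ is tidy for all powers of two $\delta\ge\lambda$. Let $W$ be a set of at most $2k/\Delta_0$ machines. In polynomial time we can find a set $F$ of at most $n$ requests with $v(E\cup F)>v(E)$, with at most $D$ down requests, and with no target in $W$.*

We keep a stack $F_1,\dots,F_l$ of sets of requests and write $E_h=F_1\cup\dots\cup F_h$. To *prune* the stack, first delete the requests that are parallel to ordinary edges. Then fix, for each $h$, at most $\lceil k\rceil$ disjoint chains that attain $v(E_h)$, and delete all requests that lie on none of these chains. Pruning preserves every $v(E_h)$.

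After pruning, a machine with a level request is called *dirty*. Its huge seat fails to admit some huge job, so its value exceeds $H+R-1$. Closing it therefore gains at least $1/3$.

> **Clean$(\delta)$.** Repeat the following.
>
> 1. Prune. Let $Q$ consist of the dirty machines and the bad machines of $P_\delta$. If $|Q|\le\delta k$, stop.
> 2. Extend $\mathcal L$. Guard every machine of $P_\delta$ that has a dominant class. Close every non-closed machine that has a request. Make each other machine of $Q$ single, using a seat below its dominant class. Among the new active seats, put first the pivots of the passing requests of $F_1$, then those of $F_2$, and so on.
> 3. Apply Run with $g=\varepsilon|Q|/4$, and drop the extension.
> 4. For each of these pivots that was deleted, turn the ordinary edges it had before the Run into requests with empty plans, ending in the same slot. Add them to the first $F_h$ that had a passing request there.

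Nothing is added to a machine while it has a request. So old requests remain valid or become void, and each machine has at most two empty slots with edges. The requests of step 4 are valid too: a medium one satisfies (R1), and a huge one is trivial.

Whenever we call Clean with a nonempty stack, we will have $\delta\ge\max\{\Delta_0,\Delta_0^{2^{l-2}}\}$, and each $F_h$ will have at most $2Dk$ down requests. By (2), the number of non-level requests after pruning is then at most
$$4l^2k/\varepsilon^4\le\varepsilon^3\delta k.\tag{3}$$

**Claim 1.** *Clean$(\delta)$ decreases no $v(E_h)$ and satisfies the hypothesis of Proposition 2. At its end, $P_\delta$ is tidy and at most $\delta^2k$ requests remain.*

*Proof.* Let $S$ consist of the active seats of $\mathcal L$ and the pivots of the passing requests in $E_h$. This is an initial segment of the order in step 2. Let $X$ consist of the empty slots and of copies of these pivots, each with all its edges in $G(E_h)$. Before the Run, $(B\setminus S)\cup X$ describes exactly $G(E_h)$. After step 4, it describes a subgraph of $G(E_h)$. By Lemma 1, $v(E_h)$ does not decrease.

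Making a bad machine single gains at least $\varepsilon(1-\eta)$. The guards cost at most $\varepsilon^2\delta k$. By (3), at most $\varepsilon^3\delta k$ machines with a request are not dirty. So the gain is at least
$$\varepsilon|Q|/2-3\varepsilon^3\delta k-\varepsilon^2\delta k-3\mu k\ \ge\ g.$$

Let $\Psi$ be the total value on the dirty machines plus the value of the seats below the dominant class on the bad machines of $P_\delta$. Then $\Psi\le4|Q|$. No machine becomes dirty, and the guards prevent new low seats in $P_\delta$. So each Run lowers $\Psi$ by at least $g/10-\mu k-2\varepsilon^3\delta k=\Omega(k)$.

At the end, each of the $l$ families of chains uses at most one level request per dirty machine. Hence at most $(l+1)\delta k\le\delta^2k$ requests remain if the stack is nonempty. ∎

The next procedure collects chains. A deeper call finds fewer chains and allows them to be longer. Since pruning changes the stack, the symbols $E$ and $F$ always denote the current contents.

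> **Grow$(\Delta,W)$.** Let $E$ be the union of the stack, $N=\lceil k/\Delta\rceil$, and $v^*=v(E)+N$. If $\Delta\ge2(n+m)$, put the set $F$ of Lemma 5 on the stack and return. Otherwise put $F=\emptyset$ on the stack and repeat the following.
>
> 1. Call Clean$(\delta)$ for $\delta=2\Delta,4\Delta,\dots,\Delta^2$. If $v(E\cup F)\ge v^*$, return.
> 2. Let $W'=\{u:a_F(u)>2\Delta^3\}$. Call Grow$(\Delta^2,W\cup W')$, which puts a set $F'$ on the stack.
> 3. Call Clean$(\Delta)$.
> 4. Move some requests from $F'$ to $F$, as described below. Remove $F'$ from the stack.

We call Clean$(\delta)$ for $\delta=\lambda,2\lambda,\dots,\Delta_0$ with the empty stack, then Grow$(\Delta_0,\emptyset)$, and then Clean$(\Delta_0)$.

**Claim 2.** *Grow$(\Delta,W)$ makes at most $\Delta^{42}$ iterations. On return, $v(E\cup F)\ge v^*$, the set $F$ has at most $DN$ down requests and no target in $W$, and $\|a_F\|^2\le\Delta^{12}k$.*

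*Proof.* Step 4 will move requests in *bundles*. Each bundle has at most $D$ down requests, and moving $q$ bundles raises $v(E\cup F)$ by at least $q$. A bundle is moved only while $v(E\cup F)<v^*$. So at most $N$ bundles are moved in total, and fewer than $k/\Delta$ have been moved whenever step 2 starts.

We first check the hypotheses of Lemma 5. By Claim 1, $F$ has at most $\Delta^2k$ requests after step 4, and requests added by Clean have empty plans. Hence $|W'|\le k/\Delta$. Summing over the enclosing calls shows that, at the start of any call,
$$|W|\le2k/\Delta_0,\qquad v(E)\le2\mu k+2k/\Delta_0\le3k/\Delta_0,$$
and that $E$ has at most $2Dk/\Delta_0$ down requests. In particular, $v^*\le\lceil k\rceil$.

Also, $P_\delta$ is tidy at the start for all powers of two $\delta\in[\lambda,\Delta]$. It stays tidy during the call, because every Run inside the call guards $P_\Delta$. Step 1 extends this property up to $\Delta^2$ for the next call. If $\Delta\ge2(n+m)$, then $P_\Delta=\mathcal M$ and $N=1$. So Lemma 5 applies, and $\|a_F\|^2\le4n^2\le\Delta^{12}k$.

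Now we describe step 4, assuming the claim for $\Delta^2$. Let $N'=\lceil k/\Delta^2\rceil$, and let $v_0$ be the value of $v(E\cup F)$ at the start of step 2. After step 3, we have $v(E\cup F\cup F')\ge v_0+N'$. If $v(E\cup F)\ge\min\{v^*,\,v_0+N'/(2D+2)\}$, we move nothing.

Otherwise, a maximum matching of $G(E\cup F)$ has at least $N'-N'/(2D+2)$ disjoint augmenting paths in $G(E\cup F\cup F')$. For each path, consider its requests from $F'$. At most $DN'/(D+1)$ of these sets have more than $D$ down requests. By Claim 1, at most $k/\Delta^3$ of them have more than $\Delta^5$ requests. The remaining sets are the bundles. Their number is at least $N'/(2D+2)-k/\Delta^3\ge k/\Delta^3$.

Let $a$ be the target vector of the bundles moved so far in this step. While $v(E\cup F)<v^*$ and some remaining bundle $\pi$ has $\langle a,a_\pi\rangle\le1$, move it to $F$. The entries of $a_\pi$ sum to at most $2\Delta^5$ and vanish on $W'$. So each move raises $\|a_F\|^2$ and $\|a\|^2$ by at most
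$$8\Delta^8+2+4\Delta^{10}\le\Delta^{11}.$$
As $N\le2k$, this gives $\|a_F\|^2\le\Delta^{12}k$.

Suppose that the step stops after $q$ moves without reaching $v^*$. Every remaining bundle has inner product above 1 with $a$. By Cauchy–Schwarz,
$$k/\Delta^3-q\ \le\ \|a\|\,\|a_{F'}\|\ \le\ \sqrt{q\Delta^{11}\cdot\Delta^{24}k}.$$
Hence $q\ge k/\Delta^{42}$. So each iteration either reaches $v^*$ or raises $v(E\cup F)$ by at least $\lceil k/\Delta^{42}\rceil\ge N/\Delta^{41}$. This bounds the number of iterations. ∎

The parameter $\Delta$ is squared from one depth to the next. So Grow is called at most $\Delta^{42}$ times with parameter $\Delta$, and Clean$(\delta)$ is called $(2+\delta)^{O(1)}$ times. All parameters are polynomial in $n+m$. One call of Clean$(\delta)$ has $O(y)$ Runs with $g\le yk$, and none unless $\delta\le4y/\varepsilon$. The whole sequence is therefore cheap.

At the end, $E=F_1$ has at most $\Delta_0^2k$ requests, satisfies $\|a_E\|^2\le\Delta_0^{12}k$, and supports at least $k/\Delta_0-2\mu k$ disjoint chains. At most two of these end on the same machine. This proves Lemma 3. ∎

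### 4.3 Proof of Lemma 5

Take a maximum family of $\nu\le3k/\Delta_0$ disjoint chains. Augmenting the seating along them gives a maximum matching $M$ of $G(E)$. Its unmatched jobs are the occupants of all but $\nu$ active seats.

Let $V$ consist of $W$, the machines closed since the start of the call, and the machines of the non-level requests on these chains. By (2), $|V|\le\varepsilon^3k$. Put $\mathcal M'=\mathcal M\setminus(U_0\cup V)$. On $\mathcal M'$, the matching $M$ gives every inactive seat a job of its class, and it leaves all empty slots unmatched.

A small job on $i\in\mathcal M'$ is *stuck* if it can be assigned to no other machine of $\mathcal M'$. Let $r_i$ be the weight of the stuck jobs on $i$. Give every other small job on $i$ a target in $\mathcal M'$. A *candidate* is a request on a machine of $\mathcal M'$ that has this plan and satisfies (R1)–(R3).

Consider the $M$-alternating paths that start at unmatched jobs and whose non-matching edges are candidates or ordinary edges to seats on $\mathcal M'$. The *length* of a path is its number of down candidates. If some empty slot is at distance at most $D$, let $F$ be the set of candidates on a shortest path to it, and we are done. Suppose that there is no such slot.

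Fix $d\in\{0,\dots,D-1\}$. Let $Z$ consist of the unmatched jobs, the $M$-partners of the seats at distance at most $d$, the active small jobs, and the stuck jobs. Since the LP covers every job once,
$$z(Z)=\sum_i\mathbb E\,z(C_i\cap Z).\tag{4}$$

For $i\in\mathcal M'$, let $o_i$ be $r_i$ plus the value of those seats on $i$ that are active or at distance at most $d$. Let $C_i'$ be $C_i\cap Z$ without the active small jobs. It consists of stuck jobs of $i$ and at most one big job.

Define $\chi_i=0$ if $i$ is free and $\chi_i=2\varepsilon$ if $i$ is double. If $i$ is single, let $\chi_i=0$ when $C_i$ has a job of class $\kappa_i$, and $\chi_i=\varepsilon$ otherwise. Then $\mathbb E\chi_i$ is the credit of $i$.

**Claim 3.** *For $i\in\mathcal M'$, always $o_i-z(C_i')\ge\chi_i-1$. Moreover, $o_i-z(C_i')\ge\chi_i$ unless $C_i'$ has a big job $j$ for which one of the following holds.*

- *(a) Machine $i$ is guarded, and $z_j$ is below its dominant class.*
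- *(b) The pair $(j,i)$ is blocked, and $i$ is bad.*
- *(c) The pair $(j,i)$ is blocked, and the pivot of $i$ is at distance exactly $d+1$.*

*Proof.* The active seats on $i$ have value at least $\chi_i$. This gives the first statement. It also gives the second whenever $z(C_i')$ is at most $r_i$ plus the value of the inactive seats counted in $o_i$. In particular, we may assume that $C_i'$ has a big job $j$. Assume that (a), (b) and (c) fail. We use the first case that applies.

1. *Machine $i$ is locked for $z_j$.* If $i$ is double, its active seats have value at least $1\ge z_j+2\varepsilon$. Otherwise $i$ is single and $z_j\le\kappa_i$, so $\kappa_i-z_j\ge\chi_i$.
2. *Job $j$ has an ordinary edge to a seat on $i$.* This seat has value $z_j$ and is counted in $o_i$.
3. *Job $j$ is huge and $r_i+w_j>R'$.* Then $z(C_i')\le H+1-w_j<r_i$.
4. *None of the above.* Then (R1) holds for $(j,i)$. If the pair is blocked, we have
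$$z(C_i')\le H+1-w_j<r_i+\kappa_i-3\varepsilon.\tag{5}$$
Suppose that $i$ is single. If the pair were not blocked, it would be a final candidate, and an empty slot would be at distance at most $d$. So (5) holds, and it suffices.

   Suppose that $i$ is free. As (b) fails, the pair is a candidate, and as before it must be passing. If $z_j\le\kappa_i$, the pivot is at distance at most $d$ and pays for $j$. Otherwise the candidate is down, and hence blocked. As (c) fails, the pivot is again at distance at most $d$, and (5) suffices. ∎

For $i\notin\mathcal M'$ we use $z(C_i\cap Z)\le1$. The value of the active items on $i$, minus 1, equals the credit if $i$ is closed. Otherwise $i\in V$, and it is at least the credit minus 2. Since (1) fails, the active small jobs contribute less than $k/10$ to the terms of (4) with $i\in\mathcal M'$. Event (a) has probability at most $\eta$ on each guarded machine. Thus (4) and Claim 3 bound the current surplus by
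$$\Sigma\ \le\ \nu+2|V|+\frac k{10}+\sum_{i\in\mathcal M'}\Pr[\text{(b) or (c) occurs on }i].\tag{6}$$

If $C_i$ has a job $j$ with $(j,i)$ blocked, then $r_i>1-w_j+3\varepsilon$. So $C_i$ misses stuck jobs of $i$ of weight more than $\varepsilon$. The expected missing weight is
$$\theta_i=\sum_{j\text{ stuck on }i}w_j\sum_{u\in U_0\cup V}x_{uj},$$
so this event has probability at most $\theta_i/\varepsilon$. Also, $\sum_i\theta_i\le|U_0\cup V|\le2k/\varepsilon$.

On each machine, (c) can occur for only one value of $d$. We may therefore choose $d$ so that (c) contributes at most $2k/(\varepsilon^2D)=2\varepsilon k$ to (6).

For (b), tidiness implies that the first $h$ machines include at most $\lambda k+2\lambda h$ bad ones, for every $h$. Summation by parts gives
$$\sum_{i\text{ bad}}\omega_i\le2\lambda k+2\lambda k/\varepsilon\le4\varepsilon^2k.$$
A job that is stuck on $i$ but was not there at the start came from $U_0\cup V$. Such jobs weigh at most $\mu k+2|V|$ in total. The LP puts weight at most $|V|$ on $V$. Hence
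$$\sum_{i\in\mathcal M'\text{ bad}}\theta_i\le4\varepsilon^2k+\mu k+3|V|\le5\varepsilon^2k,$$
and (b) contributes at most $5\varepsilon k$.

Now (6) gives $\Sigma<k/2$. This contradicts $\Sigma\ge(1-3\mu)k$. ∎

### 4.4 Proof of Lemma 4

Since $|E|=O(k)$, we may keep $\Omega(k)$ chains that have $O(1)$ requests each.

From now on, small jobs may arrive on the machine of a request. A job that is there now keeps its place in the plan. Any other job that arrives gets its present machine as its target. The jobs without a target thus always weigh at most $r$.

We work with *simple* extensions $\mathcal K$, obtained from $\mathcal L$ by making some free machines single. Requests and chains for $\mathcal K$ are defined as for $\mathcal L$. Let $p(\mathcal K)$ be the progress on $\mathcal K$, including all progress on $\mathcal L$ since the call began. The gain of $\mathcal K$ is at least $-3p(\mathcal K)$, and $\mathcal K$ has at most $2p(\mathcal K)$ closed machines outside $U_0$.

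Consider requests on distinct machines, and any set $Y$ of machines. At any time, the jobs on the requests' machines that have a target in $U_0\cup Y$ weigh at most
$$p(\mathcal K)+2|Y|+O\big(\sqrt{k|Y|}\big).\tag{7}$$
The first two terms cover the arrivals. The last term covers the original plans, by Cauchy–Schwarz.

Give each request a private slot that admits only its job. A set $X$ of requests is *linked* if these slots and all inactive seats of $\mathcal K$ can be matched simultaneously. The first requests of disjoint chains are linked, as we see by shifting jobs along the ordinary edges before them.

The number of inactive seats grows by at most $2p(\mathcal K)$. So Lemma 1 gives:

> **(L)** If $X$ was linked at some time, then every $X'\subseteq X$ later has a linked subset of size at least $|X'|-2p(\mathcal K)$.

**Claim 4.** *For every constant $\gamma>0$ there is a constant $\gamma'>0$, independent of $\mu$, with the following property. If a simple extension $\mathcal K$ has a linked set $X$ of at least $\gamma k$ final requests on distinct machines, then we can reach $p(\mathcal K)\ge\gamma'k$ with legal operations and a cheap sequence of Runs.*

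*Proof.* We stop as soon as $p(\mathcal K)\ge\gamma'k$. The constants hidden below may depend on $\gamma$, and we choose $\gamma'$ much smaller than all of them.

Say that a request *fits* if its job fits on its machine. Suppose that, at some point, at least $8\gamma'k$ non-void requests of $X$ fit. By (L), one of them is linked, so an Exchange for it deletes an active seat. The others still fit afterwards. While $p(\mathcal K)<\gamma'k$, fewer than $4\gamma'k$ of them have been used or have become void. So we can repeat this until we are done.

We may therefore assume throughout that fewer than $10\gamma'k$ requests fit or are void. Discard those that do so at the start. They include all trivial requests.

**Step 1: evicting big jobs.** Call a request $(j,i)$ *ready* if $i$ has no huge seat and, when $j$ is huge,
$$r+w_j+(\text{value of the seats on }i)\le R'.$$
While fewer than half of the requests in $X$ are ready, perform the following round.

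Discard the ready and the void requests. By (R1), each remaining machine has a seat. If it has at least two, make it double, which gains at least $\varepsilon$.

If it has exactly one seat, this seat is not the pivot. Otherwise the request, being final, would not be blocked, and the pivot would be medium, so the request would be ready. Hence the machine is free, and the class of the seat is not dominant. Make the machine single, which gains at least $\varepsilon\eta$.

Apply Run to this extension of $\mathcal K$ with $g=\varepsilon\eta|X|/2$, and drop the extension. At least $(g/10-\gamma'k)/2=\Omega(|X|)$ of these machines have lost a seat. Keep only their requests.

Unless they have become void, these requests are still valid and final. Indeed, a seat can be created only on a machine that was made single with a medium seat, say of class $c$. Its request was not ready, so its job is huge. If $\kappa_i$ exists, then $c>\kappa_i$. For a blocked request this follows from (R2) and $c\ne\kappa_i$. Otherwise it follows from $r+\kappa_i+w_j\le R'<r+c+w_j$. All new seats have class above $c$, so they violate no condition and create no pivot.

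In each round, every kept machine either raises its lowest class, or keeps it and has fewer seats. A machine has at most three seats, so there are at most $3/\varepsilon$ rounds. We end with a set $X$ of $\Omega(k)$ ready requests.

**Step 2: separating the targets.** Call the closed machines of $\mathcal K$ *saturated*, and scan $X$. Select a request if its machine is unsaturated and its jobs with saturated targets weigh at most $\varepsilon$. In that case, *book* all its other jobs that have targets. Then saturate its machine, as well as every machine to which weight at least $\varepsilon^2$ is now booked.

Let $X'$ be the set of selected requests, $I$ the set of their machines, and $Y$ the final set of saturated machines outside $U_0$. By construction and (7),
$$|Y|\le2\gamma'k+(1+2/\varepsilon^2)|X'|,\qquad |X|\le|Y|+\frac1\varepsilon\Big(\gamma'k+2|Y|+O\big(\sqrt{k|Y|}\big)\Big).$$
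Hence $|X'|=\Omega(k)$.

The *owner* of a machine outside $I$ is the last request that booked a job to it. Machines in $I$ have no owner. On every machine, the weight booked by non-owners is below $\varepsilon^2$.

**Step 3: evicting small jobs.** Call a machine *usable* if it is neither in $I$ nor closed in $\mathcal K$. Repeat the following.

> Push booked jobs to their targets whenever the target is usable and the job fits. Let $T$ be the set of usable targets of the booked jobs still on $I$. Extend $\mathcal K$ by closing $T$ and the non-closed machines of $I$. Apply Run with $g=\varepsilon(|T|+|I|)$, and drop the extension.

Nothing is added to $I$, so the requests stay ready. We must check the gain.

Let $f$ be the number of requests in $X'$ that have a huge job and do not fit. Each of them still has booked jobs of weight more than $R-R'-\varepsilon=\varepsilon$ on its machine. Their targets lie in $T$, in $I$, or among at most $2\gamma'k$ newly closed machines. The request either owns one of these targets or has booked all this weight as a non-owner. Therefore
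$$f\le(1+\varepsilon)(|T|+2\gamma'k)+\varepsilon|I|.$$

By Proposition 1, closing a machine of $T$ gains at least $1-H+2\varepsilon$. The machine of a non-fitting medium request has value above $R-H$, so closing it gains at least $2\varepsilon$. The machine of a non-fitting huge request has value above $R-1$, so closing it gains at least $2\varepsilon-(1-H)$. As $1-H\le1/3$, the total gain is at least
$$(1-H+2\varepsilon)|T|+2\varepsilon|I|-(1-H)f-O(\gamma'k)\ \ge\ \tfrac53\varepsilon(|T|+|I|)-O(\gamma'k)\ \ge\ g.$$

Let $\Psi=\sum_{i\in T\cup I}z(i)=O(g)$. The set $T$ only shrinks, and the pushes between two Runs move jobs from $I$ to $T$. Each Run lowers $\Psi$ by at least $g/10-\gamma'k=\Omega(k)$. By Proposition 2, the loop is cheap and terminates. It can terminate only by reaching $p(\mathcal K)\ge\gamma'k$. ∎

**Claim 5.** *For all constants $\gamma>0$ and $\ell$ there is a constant $\gamma'>0$, independent of $\mu$, with the following property. If a simple extension $\mathcal K$ has at least $\gamma k$ disjoint chains that end on distinct machines and have at most $\ell$ requests each, then the conclusion of Claim 4 holds.*

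*Proof.* We use induction on $\ell$. If at least half of the chains have only one request, apply Claim 4. Otherwise keep the longer chains, and let $X$ be the set of their first requests. This set is linked. Its requests are passing, so they lie on distinct free machines. Obtain $\mathcal K'$ from $\mathcal K$ by making these machines single, with their pivots active. No key class changes.

The parts of the chains after these pivots are chains for $\mathcal K'$. To see this, consider a later request that lies on a machine of $X$. By disjointness it is not passing. So it is final, its class exceeds the key class, and the new lock does not affect it.

By induction, we reach $p(\mathcal K')\ge\gamma_1k$ for some constant $\gamma_1>0$. If $p(\mathcal K)\ge\gamma_1k/8$, we are done. Otherwise at least $7\gamma_1k/8$ of the pivots have been deleted.

No seat of class at most $\kappa_i$ was created on any such machine $i$, and a passing request with a medium job has $z_j<\kappa_i$. So the corresponding requests of $X$ still satisfy (R1) and (R2), and they are now final for $\mathcal K$. By (L), at least $\gamma_1k/2$ of them form a linked set. Apply Claim 4. ∎

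Claim 5 with $\mathcal K=\mathcal L$ proves Lemma 4. ∎

## References

1. C. Annamalai. Lazy local search meets machine scheduling. *SIAM J. Comput.* 48, 2019.
2. C. Annamalai, C. Kalaitzis, O. Svensson. Combinatorial algorithm for restricted max-min fair allocation. *ACM Trans. Algorithms* 13, 2017.
3. É. Bamas, A. Lindermayr, N. Megow, L. Rohwedder, J. Schlöter. Santa Claus meets makespan and matroids: algorithms and reductions. *SODA* 2024. arXiv:2307.08453.
4. N. Bansal, M. Sviridenko. The Santa Claus problem. *STOC* 2006.
5. J. Biburger, N. Megow, G. Shahkarami. Online fair division under eligibility constraints. arXiv:2610.08064, 2026.
6. D. Chakrabarty, S. Khanna, S. Li. On $(1,\epsilon)$-restricted assignment makespan minimization. *SODA* 2015.
7. S. Davies, T. Rothvoss, Y. Zhang. A tale of Santa Claus, hypergraphs and matroids. *SODA* 2020.
8. T. Ebenlendr, M. Krčál, J. Sgall. Graph balancing: a special case of scheduling unrelated parallel machines. *Algorithmica* 68, 2014.
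9. P. Haxell. A condition for matchability in hypergraphs. *Graphs Combin.* 11, 1995.
10. C.-C. Huang, S. Ott. A combinatorial approximation algorithm for graph balancing with light hyper edges. *ESA* 2016. arXiv:1507.07396.
11. K. Jansen, L. Rohwedder. A quasi-polynomial approximation for the restricted assignment problem. *SIAM J. Comput.* 49, 2020.
12. K. Jansen, L. Rohwedder. Local search breaks 1.75 for graph balancing. *ICALP* 2019.
13. J. K. Lenstra, D. B. Shmoys, É. Tardos. Approximation algorithms for scheduling unrelated parallel machines. *Math. Program.* 46, 1990.
14. R. Schwartz, R. Yeheskel. Graph balancing with orientation costs. *ESA* 2019.
15. E. V. Shchepin, N. Vakhania. An optimal rounding gives a better approximation for scheduling unrelated machines. *Oper. Res. Lett.* 33, 2005.
16. O. Svensson. Santa Claus schedules jobs on unrelated machines. *SIAM J. Comput.* 41, 2012.
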